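\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\fsl}{{\mathfrak{sl}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GSpin}{GSpin}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\begin{document}

\title[Transcendence of the $p$-adic coupling constant]{Transcendence of the constant in the $p$-adic coupling of mock modular forms with newforms}
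\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $p$-adic coupling of a mock modular form with its shadow $g$ involves an exceptional constant $\gamma\in\Q_p$. For a newform $g$ of weight $2$ with integer coefficients, Guerzhoy proved that $\gamma\neq0$ at all but finitely many supersingular primes, and Tajima has extended the non-vanishing to other newforms.

We prove that, in Guerzhoy's setting, $\gamma$ is transcendental at every supersingular prime. When $g$ has no complex multiplication, we determine all linear relations with algebraic coefficients among $1$ and the entries of the crystalline Frobenius matrix, at every prime not dividing the level. In particular, $1$, $\gamma$ and the second coupling constant $\beta$ are then linearly independent over $\Qb$.
\end{abstract}

\maketitle

\section{Introduction} \label{sec_intro}

Fix a normalized newform
\[
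g=\sum_{n\geq1}b(n)q^n\in S_2(\Gamma_0(N)),\qquad q=e^{2\pi i\tau},
\]
with $b(n)\in\Z$, and put $\cE_g=\sum_{n\geq1}b(n)q^n/n$. Let $f=f^++f^-$ be a harmonic Maass form of weight $0$ which is good for $g$ in the sense of \cite{BOR}. According to \cite[Theorem 1.1]{GKO}, we may fix $\alpha\in\C$ so that
\[
\cF_\alpha=f^+-\alpha\cE_g
\]
has rational coefficients.

Let $p\nmid N$ be a supersingular prime, that is, $p\mid b(p)$. For $p\geq5$ this means $b(p)=0$. There is exactly one pair $\beta,\gamma\in\Q_p$ for which the series
\begin{equation} \label{eq_bounded}
\cF_\alpha(q)-\beta\,\cE_g(q)-\frac{\gamma}{p}\,\cE_g(q^p)
\end{equation}
has $p$-adically bounded coefficients (see \cite{G} and Section \ref{sec_overview}). The number $\gamma$ is the exceptional value in the $p$-adic coupling of \cite{GKO,BGK}. Namely, let $b(p)=0$, replace $\gamma$ in \eqref{eq_bounded} by any $\delta\neq\gamma$, and write the resulting series as $\sum c(n)q^n$. Then
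\begin{equation} \label{eq_limit}
\lim_{m\to\infty}\sum_n\frac{n\,c(p^{2m+1}n)}{c(p^{2m+1})}\,q^n=g
\end{equation}
by \cite[Proposition 1]{G}. Whether $\delta=0$ is allowed was asked in \cite{BGK}.

The first proofs that $\gamma\ne0$ concern finitely many forms with complex multiplication (CM); see \cite{AS,HJ,Dicks,T1}. Guerzhoy \cite[Theorem 1]{G} proved, for every $g$ as above, that $\gamma\neq0$ for all but finitely many $p$ with $b(p)=0$. For CM forms and most $p$, Tajima \cite{T2} found the valuation of $\gamma$ by means of \cite{BKY}. More recently, building on Candelori and Castella \cite{CC}, Tajima \cite{T3} proved non-vanishing for newforms with real coefficients, also in higher weight. He assumes that $N\geq5$, that $p\nmid6N$, and that $g(q)$ and $g(q^p)$ are independent in $p$-adic cohomology. These results do not decide whether $\gamma$ is rational.

\begin{thm} \label{thm_ss}
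For every supersingular prime $p\nmid N$, the number $\gamma$ is transcendental. If $g$ has no complex multiplication, then the four numbers
\begin{equation} \label{eq_four}
1,\qquad \beta,\qquad \gamma,\qquad \gamma^2+b(p)\beta\gamma+p\beta^2
\end{equation}
are linearly independent over $\Qb$.
\end{thm}

Thus \eqref{eq_limit} holds for every algebraic $\delta\in\Q_p$ and every $p\nmid N$ with $b(p)=0$.

At an ordinary prime, boundedness of \eqref{eq_bounded} no longer determines the pair $\beta,\gamma$. Following \cite{CC}, we then define it by the cohomological identity \eqref{eq_coh} below. With this definition $\gamma$ is, up to sign, the constant $\delta_g$ of \cite{T3}.

\begin{thm} \label{thm_ord}
If $g$ has no complex multiplication, then the numbers \eqref{eq_four} are also linearly independent over $\Qb$ for every ordinary prime $p\nmid N$.
\end{thm}

\begin{rem}
The $p$-adic period conjectures (see \cite{AF}) suggest that $\beta$ and $\gamma$ are algebraically independent when $g$ has no CM. We do not prove this. Nor do we treat higher weights or larger coefficient fields, which \cite{T3} allows. For complex periods, very strong independence theorems have just been announced (see the account in \cite{Li}). They are not used here.
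\end{rem}

In Section \ref{sec_overview} we derive both theorems from Theorem \ref{thm_E}, a statement about elliptic curves, and describe the method. Section \ref{sec_example} contains examples. Theorem \ref{thm_E} is proved in Section \ref{sec_proof}.

\section{Overview of the proof} \label{sec_overview}

We fix embeddings of $\Qb$ into $\C$ and $\C_p$. Let $E/\Q$ be an elliptic curve with good reduction at $p$. Let $\omega,\eta$ be a basis of $H^1_{\rm dR}(E/\Q)$ with $\omega$ holomorphic, and write the crystalline Frobenius on $H^1_{\rm dR}(E/\Q_p)$ as
\[
\Phi\omega=\phi_{11}\omega+\phi_{21}\eta,\qquad \Phi\eta=\phi_{12}\omega+\phi_{22}\eta .
\]
Its trace is an integer $a_p$, and its determinant is $p$.

\begin{thm} \label{thm_E}
\textup{(a)} The number $\phi_{21}$ is transcendental, unless $E$ has complex multiplication and ordinary reduction at $p$.

\textup{(b)} If $E$ has no complex multiplication, then $1,\phi_{11},\phi_{12},\phi_{21}$ are linearly independent over $\Qb$.
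\end{thm}

\begin{proof}[Proof of Theorems \ref{thm_ss} and \ref{thm_ord}]
Let $X_0(N)\to E$ be the parametrization attached to $g$, so that $a_p=b(p)$. Identify $H^1_{\rm dR}(E)$ with its image in $H^1_{\rm dR}(X_0(N))$. The differentials $\omega=d\cE_g$ and $\eta=d\cF_\alpha$ on $X_0(N)$ are defined over $\Q$ and regular outside the cusps. The form $df^++df^-$ is exact, and $df^-$ is a non-zero multiple of $\overline\omega$. Hence the classes of $\omega,\eta$ form a basis of $H^1_{\rm dR}(E/\Q)$.

In both theorems $\phi_{21}\neq0$ by Theorem \ref{thm_E}. So there are unique $\beta,\gamma\in\Q_p$ with
\begin{equation} \label{eq_coh}
\eta=\beta\omega+\frac{\gamma}{p}\,\Phi\omega .
\end{equation}
We check that this agrees with \eqref{eq_bounded} for supersingular $p$. Formal integration at the cusp $\infty$ maps cohomology to $q$-series modulo series with bounded coefficients, and it turns $\Phi$ into $q\mapsto q^p$ (see \cite[Sections 5--6]{Katz_crys}). Thus \eqref{eq_coh} implies that \eqref{eq_bounded} is bounded. The kernel of this map on $H^1_{\rm dR}(E/\Q_p)$ is $\Phi$-stable. It does not contain $\omega$, because $b(p^{2n})$ has valuation $n$. Since $X^2-b(p)X+p$ is irreducible over $\Q_p$, the kernel is zero, and no other pair makes \eqref{eq_bounded} bounded.

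From \eqref{eq_coh} and $\Phi^2=b(p)\Phi-p$ we get
\[
\gamma\phi_{21}=p,\qquad \gamma\phi_{11}=-p\beta,\qquad \gamma\phi_{12}=-(\gamma^2+b(p)\beta\gamma+p\beta^2).
\]
Both theorems now follow from Theorem \ref{thm_E}.
\end{proof}

The proof of Theorem \ref{thm_E} has the shape of a Schneider--Lang argument, carried out on a moduli space instead of an algebraic group. We place the traceless part of $\Phi$ in a quadratic space $V$ of large dimension. The construction of Kuga and Satake \cite{KS} turns the isotropic cone of $V$ into a family of abelian varieties passing through a power $E^d$. As in W\"ustholz's theorem \cite{Wu}, a linear relation gives a proper algebraic subspace. This subspace cuts out a germ $\cL$ on which Siegel modular forms have algebraic Taylor coefficients. More than $\dim\cL$ of these forms are algebraically independent on $\cL$, so we can build an auxiliary function.

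The zeros of this function are at abelian varieties isogenous to $E^d$. Quasi-isogenies of $E^d$ modulo $p^2$ put many of them on one $p$-adic polydisc, and a Schwarz lemma makes the function small there. The difficulty is that these abelian varieties have fields of definition of large degree, so an estimate at one place is not enough. We overcome it with a slowly growing chain of Galois-stable sets, in which \emph{every} point of one set has many $p$-adic neighbours in the next (Lemma \ref{lem_neighbours}). This is why $V$ must be large. All conjugates of the first non-zero Taylor term are then small, and a variant of Gel'fond's criterion gives a contradiction.

\section{Examples} \label{sec_example}

Let $g=q\prod_{n\geq1}(1-q^{4n})^2(1-q^{8n})^2$, of level $32$, and let $p\equiv3\pmod4$. By \cite[Theorem 2]{G} we have $\gamma=\pm8/\Gamma_p(1/4)^2$, where $\Gamma_p$ is Morita's function. Theorem \ref{thm_ss} therefore shows that
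\[
\Gamma_p(1/4)\ \text{ is transcendental for every prime }p\equiv3\pmod 4 .
\]
In this example $\beta=0$ for $\alpha=0$. So the second assertion of Theorem \ref{thm_ss} fails for CM forms.

The form $g=q\prod_{n\geq1}(1-q^{n})^2(1-q^{11n})^2$ has no CM, and its first supersingular primes are $2$, $19$ and $29$. Here $\beta$, $\gamma$ and $\beta/\gamma$ are transcendental for every $p\neq11$ and every admissible $\alpha$.

\section{Proof of Theorem \ref{thm_E}} \label{sec_proof}

The theorem does not depend on the basis. We take the model $y^2=4x^3-g_2x-g_3$ on which $\omega=dx/y$ is a N\'eron differential, and $\eta=x\omega$. For a principally polarized abelian variety we identify $H_1^{\rm dR}$ with $H^1_{\rm dR}$.

\subsection{A quadratic space} \label{ss_setup}

Let $k$ be a large absolute constant, fixed in Lemma \ref{lem_neighbours}, and put $d=2^{k+2}$. The regular representation of a Clifford algebra provides pairwise anticommuting signed permutation matrices $\epsilon,e_0,\dots,e_k$ of size $d$ with $\epsilon^2=-1$ and $e_i^2=1$.

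Let $H$ be the de Rham, Betti or \'etale realization of $H_1(E)$. On $H_1(E^d)=H\otimes\Z^d$ we let $t\in\fsl(H)$ act as $t\otimes\epsilon$ and $e_i$ as $1\otimes e_i$. Put
\[
T=\fsl(H)\oplus\langle e_0\rangle,\qquad Y=\langle e_1,\dots,e_k\rangle,\qquad V=T\oplus Y .
\]
Every $v=t+\sum y_ie_i\in V$ is self-adjoint for the product polarization and satisfies
\[
v^2=Q(v):=\det t+\sum y_i^2 .
\]
Let $(\ ,\ )$ be the bilinear form with $(v,v)=Q(v)$. The group $G=\GSpin(V)$ acts on $H_1(E^d)$ by symplectic similitudes, and on $V$ by $h\cdot v=hvh^{-1}$. It contains $\mathrm{GL}(H)$ and $J=\GSpin(Y)$.

By rigidity \cite[Lemma 1.1.3]{Katz_ST}, the endomorphism $\varphi=p^2(2\,\mathrm{Frob}-a_p)$ of $E\bmod p$ lifts to $E\bmod p^2$. It acts with trace zero on the Tate modules away from $p$, and as $\pm p^2(2\Phi-a_p)$ on $H_{\rm dR}\otimes\Q_p$. In each of these realizations put
\[
\lambda=\varphi+e_0\in T,\qquad \kappa=Q(\lambda)=p^4(4p-a_p^2)+1>0 .
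\]
Define $v_0\in\fsl(H_{\rm dR})$ by $v_0\omega=0$ and $v_0\eta=\omega$. Its image on $H_1^{\rm dR}(E^d)$ is the Hodge filtration, and
\[
\varpi:=(v_0,\lambda)=\pm p^2\phi_{21}\in\Z_p .
\]
Let $W$ be the smallest $\Qb$-subspace of $T_{\rm dR}\otimes\Qb$ with $\lambda\in W\otimes\C_p$.

\begin{prop} \label{prop_W}
If $\varpi\neq0$, then $W\otimes\C$ contains $v_0$ and is defined over $\Q$ in the Betti realization.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm_E}, assuming Proposition \ref{prop_W}]
Suppose first that $\varpi=0$. Then $\Phi$ preserves the Hodge line. So it has an eigenvalue in $\Q_p$, and the reduction is ordinary. Moreover $\varphi$ lifts to characteristic zero by Grothendieck--Messing theory \cite{Messing}, so $E$ has CM. This case is excluded in both (a) and (b).

Thus $\varpi\neq0$, and $W\otimes\C$ contains $v_0$ and its complex conjugate $\overline v_0$. If $\varpi$ were algebraic, then $v_0-\varpi e_0$ would be orthogonal to $W$, since it is orthogonal to $\lambda$. But $(v_0-\varpi e_0,\overline v_0)=(v_0,\overline v_0)\neq0$. This proves (a).

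The Betti coordinates of $v_0$ are proportional to $1,\tau,\tau^2$, up to signs, where $\tau$ is a period ratio of $E$. Without CM these are linearly independent over $\Q$, so $W\supset\fsl(H)$. As $\lambda\notin\fsl(H)$, we get $W=T$. This is (b).
\end{proof}

From now on we assume that $\varpi\neq0$ and that Proposition \ref{prop_W} fails. Then $W\neq T$, so $r:=\dim W-1\leq2$. Choose a basis $t_0,\dots,t_r$ of $W$ with $(v_0,t_0)=1$ and $(v_0,t_i)=0$ for $i\geq1$, and write
\[
\lambda=\varpi(t_0+s_1t_1+\dots+s_rt_r),\qquad s=(s_1,\dots,s_r)\in\C_p^r .
\]
By the minimality of $W$, the numbers $1,s_1,\dots,s_r$ are linearly independent over $\Qb$. So $s$ is not algebraic if $r\geq1$.

If $r=2$, then $s$ lies on an irreducible conic over $\Qb$. Indeed, the form $t+y_0e_0\mapsto\det t-(\kappa-1)y_0^2$ vanishes at $\lambda$. It is non-degenerate on $T$, hence non-zero on $W$, and it is irreducible on $W$ by minimality. Let $K$ be a number field over which the $t_i$ are defined, together with the conic and a parametrization of it when $r=2$.

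Let $\cL$ be the germ at $v_0$ of the quadric $Q=0$ in the affine space $v_0+W+Y$. Its points are
\[
v=v_0+\sum_{i=0}^rz_it_i+y,\qquad 2z_0+Q\Big(\sum_{i=0}^rz_it_i\Big)+Q(y)=0 .
\]
Thus $\cL$ is smooth of dimension $n=k+r$, with coordinates $y\in Y$ and $z=(z_1,\dots,z_r)$. We give weight $1$ to each $y_i$ and weight $2$ to each $z_i$. Then $z_0$ is an algebraic power series over $K$, and
\begin{equation} \label{eq_z0}
z_0=-\tfrac12Q(y)+\text{terms of higher weight}.
\end{equation}
Over $\C_p$ we also use the coordinates $(y,z')$ with $z'=z-z_0s$. They define the same weighted order. Note that $z'$ records the class of $v-v_0$ modulo $\C_p\lambda+Y$.

Fix a small power $r_0$ of $1/p$, and let $\cB$ be the polydisc $|y|_p,|z|_p\leq r_0$. We take $r_0$ so small that $z_0$ converges on $\cB$, that $v\equiv v_0\pmod{p^2}$ there, and that $(y,z)\mapsto(y,z')$ is an automorphism of $\cB$. Next fix a positive multiple $B$ of $2p\kappa$ with $|B|_p\leq r_0/p$. We take $|B|_p$ so small that $\cB$ is preserved by every element of $G(\Q_p)$ which is congruent to $1$ modulo $B$ and preserves $v_0+W+Y$.

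Below, $\ell$ is a large prime. The letter $C$ and all implied constants are independent of $\ell$.

\subsection{Lattices} \label{ss_lattices}

Put $\hat\Z'=\prod_{\ell'\nmid B}\Z_{\ell'}$ and $\A'=\hat\Z'\otimes\Q$. Let $\Z_{(B)}$ be the ring of rationals with denominator prime to $B$. In this subsection we use the \'etale realization over $\A'$.

Let $\Lambda_0$ be the Tate module of $E^d$ over $\hat\Z'$. By a \emph{lattice} $\Lambda$ we mean $h\Lambda_0$ with $h\in G(\A')$. We attach to it
\[
L(\Lambda)=\{v\in V_{\A'}: v\Lambda\subset\Lambda\}=h\cdot L(\Lambda_0).
\]
This module is unimodular for $Q$. Indeed $(v,v')=\tr(vv')/2d$ and $B$ is even, so $L(\Lambda_0)=T_0\oplus\hat\Z'^k$, where $T_0$ is spanned by $e_0$ and the traceless endomorphisms of the Tate module of $E$.

Call $\Lambda$ \emph{$R$-good} if $L=L(\Lambda)$ has the following two properties.
\begin{enumerate}
\item[(i)] $\ell T_0\subset L$.
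\item[(ii)] For all $t\in T_0$ and $y_0\in\R^k$ there is $y\in\Z_{(B)}^k$ with $t+y\in L$ and $|y-y_0|\leq R$.
\end{enumerate}
Here $|\cdot|=Q^{1/2}$ is the Euclidean length. The lattice $\Lambda_0$ is $\sqrt k$-good.

Let $\Gamma\subset J(\Q)$ be the subgroup preserving $\Z_{(B)}^d$ and $\Z_{(B)}^k$. The set of $R$-good lattices is stable under $\Gamma$, which fixes $T$. It is also stable under $\Gal(\Qb/\Q)$, which preserves $T_0$ and fixes $Y$.

\begin{lem} \label{lem_reduced}
There is a positive integer $\Delta_0\leq\ell^C$ such that every lattice satisfying \textup{(i)} is $\Gamma$-equivalent to a lattice $\Lambda$ with $\Delta_0\Lambda_0\subset\Lambda\subset\Delta_0^{-1}\Lambda_0$.
\end{lem}

We call such lattices \emph{reduced}. There are at most $\ell^C$ of them, and the Galois group permutes them.

\begin{proof}
Let $h\Lambda_0$ satisfy (i), and work at one prime $\ell'\nmid B$. Take an orthogonal basis $b_1,\dots,b_4$ of $T_0$ with $Q(b_i)=\pm1$. The vectors $h^{-1}\cdot b_i$ lie in $\ell^{-1}L(\Lambda_0)$. We move them to the $b_i$ one at a time, as in the proof of Witt's theorem.

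Suppose that the first $i-1$ are in place and the next one is $u$. Since $Q(u+b_i)+Q(u-b_i)=\pm4$, one of these two terms has $\ell'$-adic absolute value at least $1$. Accordingly we apply $b_i(u+b_i)$ or $e_1(u-b_i)$. This element of $G$ sends $u$ to $b_i$ and fixes $b_1,\dots,b_{i-1}$. It and its inverse map $\Lambda_0$ into $\ell^{-C}\Lambda_0$.

It follows that $h\in J(\A')h'$ with $h'^{\pm1}\Lambda_0\subset\ell^{-C}\Lambda_0$. By the finiteness of class numbers \cite{Borel}, $J(\A')$ is the product of $\Gamma$ and a fixed compact set.
\end{proof}

Put $V_0=\Z_{(B)}\lambda\oplus\Z_{(B)}^k$, on which $Q$ is positive definite, and put $a_0=\ell\lambda$. For $a\in a_0+2\kappa BV_0$ with $Q(a)=Q(a_0)$, define
\begin{equation} \label{eq_rho}
\rho_a=\frac{a_0(a+a_0)}{2Q(a_0)}=1+\frac{a_0(a-a_0)}{2\kappa\ell^2}.
\end{equation}
This is a unit of the Clifford algebra of $V_0$, congruent to $1$ modulo $B$. So it is a prime-to-$B$ quasi-isogeny of $E^d\bmod p^2$, and it defines elements of $G(\A')$ and of $G(\Q_p)$. It preserves $V_0$, fixes $V_0^\perp$, and sends $a$ to $a_0$.

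An \emph{$m$-grid} is a subset of a ball $y_0+p^e\Z_p^k$ which meets all $p^{mk}$ cosets of $p^{e+m}\Z_p^k$ in that ball.

\begin{lem} \label{lem_neighbours}
If $k$ is large enough, the following holds for all large $\ell$. Let $\ell^{1/2}\leq R\leq2\ell^{1/2}$ and $p^m\leq(\log\ell)^4$, and let $\Lambda$ be $R$-good. Then there is a set of vectors $a$ as above, whose $Y$-components form an $m$-grid, such that every $\rho_a\Lambda$ is $(R+\ell^{2/5})$-good.
\end{lem}

\begin{proof}
Write $x\preceq x'$ for $|x|=O(\ell^{c/k}x')$ with an absolute constant $c$. We choose $k$ so that each of the finitely many exponents $c/k$ below is less than $1/100$.

Let $L=L(\Lambda)$, $M=L\cap V_0$ and $M_0=L\cap\Z_{(B)}^k$. Both $M$ and $M_0$ are positive definite integral $\Z$-lattices. By (ii), $M_0$ has covering radius at most $R$. Its determinant divides $\ell^8$. Indeed, $M_0$ is unimodular at the primes of $B$, and elsewhere it is the orthogonal complement of $L\cap T\supset\ell T_0$ in the unimodular module $L$.

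Given at most ten vectors of $M$ of length at most $\ell$, their orthogonal complement in $M_0$ has rank at least $k-10$ and determinant at most $\ell^{28}$. Its successive minima are at least $1$. So by Minkowski's second theorem it contains four independent vectors $b_i$ of length $\preceq1$. The form $Q(\sum c_ib_i)-c_0^2$ is indefinite in five variables, hence isotropic. By \cite{Cassels} it has a non-trivial integral zero bounded by a fixed power of its coefficients. We conclude:
\begin{equation} \label{eq_short}
\text{the complement contains a non-zero vector of integer length }\preceq1 .
\end{equation}

\emph{Step 1: auxiliary vectors.} Put $c_1=\lfloor\ell^{1/3}\rfloor$. By (ii) there are $x_0,x_1\in M$ with $\lambda$-coordinates $1$ and $-c_1$ and with $Y$-components of length at most $R$. Choose pairwise orthogonal primitive vectors $w_0,w_1,w_2\in M_0$ of length $\preceq1$, orthogonal to $x_0$ and $x_1$. The positive generator of the ideal $(M_0,w_0)$ divides both $\ell^8$ and $Q(w_0)<\ell$. So $(u_0,w_0)=1$ for some $u_0\in M_0$.

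Put $n_0=pQ(w_1)$ and $n_1=n_0p^m$. We construct one vector $a$ for each of the $p^{mk}$ classes modulo $n_1M_0$ in $u_0+n_0M_0$.

Take a representative $u_1$ of such a class with $|u_1|\leq n_1R$. By adding multiples of $n_1w_0$, $n_1w_1$ and $n_1w_2$ in turn, we arrange that the integers $A_i=(u_1,w_i)$ are positive and that
\begin{gather*}
A_0\preceq1,\qquad A_1\equiv1\pmod{A_0},\qquad \ell^{1/3}\leq A_1\leq2\ell^{1/3},\\
\ell^{1.1}\leq c_1\ell-Q(u_1)\leq2\ell^{1.1}.
\end{gather*}
The congruence can be met because $A_0\equiv1\pmod{n_0}$ is prime to $n_1Q(w_1)$. The last condition can be met because $Q(u_1)$ starts at a value $\preceq\ell$ and moves in steps $\preceq\ell^{2/3}$. Now $A_2\asymp\ell^{2/3}|w_2|$, and the component of $u_1$ orthogonal to $w_2$ has length $\preceq\ell^{1/2}$.

\emph{Step 2: the quadratic equation.} Using \eqref{eq_short} four times and rescaling, choose pairwise orthogonal non-zero $\zeta_1,\dots,\zeta_4\in M_0$ with a common norm $Q(\zeta_i)=\nu\preceq1$. We take them orthogonal to $x_0,x_1,u_1,w_0,w_1,w_2$.

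Choose a positive integer $n_3\preceq1$ in $1+n_1\Z_p$ which is divisible by every prime factor of $\nu$ other than $p$. Put $n_2=Bn_1n_3$, and consider the polynomial
\[
\psi(c)=(c_1-c)\ell-Q\big(u_1+n_2(x_1+cx_0)\big)\in\Z[c].
\]
Every prime factor of $\nu n_1$ divides $n_2$ and is less than $\ell$. Modulo such a prime, $\psi$ is linear with slope $-\ell\neq0$. By Hensel's lemma there is $0\leq c<\nu n_1^2$ with $\nu n_1^2\mid\psi(c)$.

Since $x_0,x_1$ are orthogonal to $w_2$, we have $\psi(c)-(c_1\ell-Q(u_1))\preceq\ell$. Hence $0<\psi(c)<3\ell^{1.1}$. By Lagrange's theorem, $\psi(c)=\nu n_1^2(m_1^2+\dots+m_4^2)$ with $m_i\in\Z$. Set
\[
u=u_1+n_2(x_1+cx_0)+n_1\sum m_i\zeta_i,\qquad n'=2\kappa n_2,\qquad a=a_0+n'u\in M .
\]
Then $Q(u)=(c_1-c)\ell$ and $(a_0,u)=\kappa n_2(c-c_1)\ell$. Therefore $Q(a)=Q(a_0)$. Moreover
\begin{equation} \label{eq_u}
(a,w_i)=n'A_i,\qquad \Big|u-\frac{A_2}{Q(w_2)}w_2\Big|=O(\ell^{0.55}).
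\end{equation}
The $Y$-component of $a$ lies in $2\kappa Bn_1(u_1+n_1\Z_p^k)$. As the class of $u_1$ varies, these components form an $m$-grid.

\emph{Step 3: the new lattice is good.} We have $L(\rho_a\Lambda)=\rho_a\cdot L$. Since $\kappa$ is a unit of $\hat\Z'$, there is an orthogonal splitting $T_0=T_1\oplus\hat\Z'\lambda$. Property (i) holds because $\rho_a$ fixes $T_1$ and sends $a\in L$ to $\ell\lambda$.

For (ii), let $t=t'+c'\lambda$ with $t'\in T_1$, and let $y_0\in\R^k$. By (i) we may assume $c'\in\Z$. Put $b_0=\rho_a^{-1}\cdot(c'\lambda+y_0)\in V_0\otimes\R$. It suffices to find $b\in V_0$ with
\begin{equation} \label{eq_b}
t'+b\in L,\qquad (b-b_0,a)=0,\qquad |b-b_0|\leq R+\ell^{2/5},
\end{equation}
for then $\rho_a\cdot b=c'\lambda+y$ with $y$ as required.

Choose an integer $c''\equiv c'\pmod{n'}$ within $n'$ of the $\lambda$-coordinate of $b_0$. By (ii) for $L$, there is $b_1\in V_0$ with $\lambda$-coordinate $c''$ such that $t'+b_1\in L$ and $|\xi|\leq R+n'\sqrt\kappa$, where $\xi=b_1-b_0$. The number $(b_1,u)=(t'+b_1,u)$ lies in $\hat\Z'\cap\Z_{(B)}=\Z$. Hence
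\[
e:=\frac{(\xi,a)}{n'}=\kappa\ell\,\frac{c''-c'}{n'}+(b_1,u)
\]
is an integer. By \eqref{eq_u},
\[
e=\frac{(\xi,a_0)}{n'}+(\xi,u)=A_2\frac{(\xi,w_2)}{Q(w_2)}+O(\ell^{1.05}).
\]
Let $h_2$ be the integer nearest to $e/A_2$. Since $A_0$ and $A_1$ are coprime, we can write $e-h_2A_2=h_0A_0+h_1A_1$ with integers $0\leq h_0<A_1$ and $h_1\preceq\ell^{1/3}$.

The vector $b=b_1-\sum h_iw_i$ satisfies the first two conditions in \eqref{eq_b}. Finally, $b-b_0$ differs from the orthogonal projection of $\xi$ onto $w_2^\perp$ by a vector of length $O(\ell^{0.39})$. This gives the third condition.
\end{proof}

\subsection{Taylor expansions of Siegel modular forms} \label{ss_forms}

Fix an even weight $w$ for which the Siegel modular forms of degree $d$ and level one embed the coarse moduli space in a projective space. These forms have a basis with integer Fourier coefficients, and its elements are geometric modular forms over $\Z$ \cite[Chapter V]{FC}. Let $F$ be an element of this basis.

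Let $A$ be a principally polarized abelian scheme of dimension $d$. Let $v$ be a self-adjoint endomorphism of $H_1^{\rm dR}(A)$ whose image is the Hodge filtration. The polarization turns $v$ into a bivector, and $\Pf(v)=v^{\wedge d/2}/(d/2)!$ generates the top exterior power of the Hodge filtration. We put $F(A,v)=F(A,\Pf(v))$.

A lattice $\Lambda$ defines a principally polarized abelian variety $A_\Lambda$ over $\Qb$ with a prime-to-$B$ quasi-isogeny from $E^d$. We use the quasi-isogeny to identify their de Rham homology. In characteristic zero, the Gauss--Manin connection identifies the formal deformations of $A_\Lambda$ with the formal Lagrangian deformations of its Hodge filtration. So a point $v$ of the formal cone $Q=0$ at $v_0$ gives a deformation $A_{\Lambda,v}$ with Hodge filtration $\im v$. Define
\[
F_\Lambda(v)=F(A_{\Lambda,v},v).
\]
Restriction to $\cL$ gives a series $F_\Lambda\in\Qb[[y,z]]$. By construction,
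\begin{equation} \label{eq_equiv}
\sigma(F_\Lambda)=F_{\sigma\Lambda}\quad(\sigma\in\Gal(\Qb/K)),\qquad
F_{h\Lambda}(y,z)=F_\Lambda(h^{-1}\cdot y,z)\quad(h\in\Gamma).
\end{equation}
For reduced $\Lambda$, the coefficients thus lie in $K_\ell=K(E[\Delta_0^2])$, a field of degree at most $\ell^C$.

\begin{lem} \label{lem_height}
There is a positive integer $\Delta\leq\ell^C$ with the following property. Let $\Lambda$ be reduced, and let $c$ be a coefficient of $F_\Lambda$ of total degree $i$. Then $i!\,\Delta^{i+1}c$ is an algebraic integer, and all conjugates of $c$ have absolute value at most $\Delta^{i+1}$.
\end{lem}

\begin{proof}
We work on the whole cone. Write the $\fsl(H)$-component of $v$ in the basis $\omega,\eta$ as $\left(\begin{smallmatrix}x_1&1+x_2\\ *&-x_1\end{smallmatrix}\right)$. Let $x$ consist of $x_1$, $x_2$ and the coefficients of $e_0,\dots,e_k$. The equation $Q(v)=0$ expresses $*$ as an element of $\Z[[x]]$. On $\cL$, the $x$'s are fixed algebraic power series in $y,z$ without constant term. By Eisenstein's theorem, it suffices to prove the lemma for the expansion in $x$.

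This expansion makes sense for every complex elliptic curve with a differential and every lattice between $\Delta_0\Lambda_0$ and $\Delta_0^{-1}\Lambda_0$ which is self-dual up to a scalar. Each coefficient is homogeneous in the differential, so it transforms as an elliptic modular form on $\Gamma(\Delta_0^2)$. We compute its $q$-expansion.

On $\C^\times/q^\Z$ the class $\eta_0=\nabla_{q\,d/dq}\,\omega$ is horizontal, and $\eta=\pm\eta_0\pm\frac1{12}E_2\,\omega$. In the basis given by $\omega,\eta_0$, the space $\im v$ is the graph of a symmetric matrix $\Xi$ over the ring $\Z[E_2][[x/144]]$, with no constant term. The deformation of $E^d$ has period matrix $\tau 1_d+\Xi/2\pi i$. Hence
\[
F_\Lambda=\upsilon\cdot(F|_w\theta)(\tau1_d+\Xi/2\pi i).
\]
Here $\upsilon$ is a unit of the same ring, independent of $\Lambda$, and $\theta\in\mathrm{GSp}_{2d}^+(\Q)$ carries the Betti lattice of $A_\Lambda$ to $\Z^{2d}$.

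Multiplying $\theta$ by an element of $\mathrm{Sp}_{2d}(\Z)$, we make it block upper triangular, with one diagonal block in Hermite normal form. The diagonal blocks and their inverses are then bounded by $\ell^C$, and $\Delta_0\theta^{\pm1}$ is integral. So for a fixed power $\Delta_1$ of $2\Delta_0$,
\[
F_\Lambda=\frac{\upsilon}{\Delta_1}\sum_Sc_S\,q^{\tr S/\Delta_1}\exp\big(\tr(S\Xi)/\Delta_1\big),
\]
where $S$ runs over positive semi-definite integral matrices and the $c_S$ are algebraic integers.

Therefore a coefficient of degree $i$, multiplied by $i!\,(144\Delta_1)^{i+1}$, has a holomorphic $q$-expansion with algebraic integer coefficients. The same holds at every cusp, since $\mathrm{SL}_2(\Z)$ permutes the lattices in question. This modular form is thus integral over $\Z[E_4,E_6,(E_4^3-E_6^2)/1728]$. The three generators take integer values at $(E,\omega)$, which proves the first assertion.

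For the second, recall the standard bound $|F(Z)|\leq C(1+\|(\operatorname{Im}Z)^{-1}\|)^{C}$ on the Siegel half-space. It shows that $|F|_w\theta|\leq\ell^C$ on a fixed neighbourhood of the period matrix of $E^d$. Cauchy's inequality now bounds the coefficients. Their conjugates are coefficients for other reduced lattices.
\end{proof}

\begin{lem} \label{lem_padic}
For every lattice $\Lambda$, the series $F_\Lambda$ converges on $\cB$ and satisfies $|F_\Lambda|_p\leq1$ there. For $\rho=\rho_a$ as in \eqref{eq_rho},
\[
F_{\rho\Lambda}(v)=F_\Lambda(\rho^{-1}\cdot v)\qquad(v\in\cB).
\]
\end{lem}

\begin{proof}
Let $\mathcal R$ be the ring of analytic functions bounded by $1$ on $\cB$, over a large finite extension of $\Q_p$. The variety $A_\Lambda$ has good reduction, and the quasi-isogeny identifies its integral de Rham homology with that of $E^d$. The universal point $v$ satisfies $v^2=0$ and $v\equiv v_0\pmod{p^2}$. So $\im v$ is a Lagrangian direct summand over $\mathcal R$ which lifts the Hodge filtration modulo $p^2$.

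The divided powers on $p^2\mathcal R$ are topologically nilpotent, also for $p=2$. Grothendieck--Messing theory \cite{Messing} gives a unique principally polarized deformation of $A_\Lambda\otimes\mathcal R/p^2$ with Hodge filtration $\im v$. The value of $F$ on it lies in $\mathcal R$. The crystal is constant, so the Gauss--Manin connection is the trivial one. Hence the Taylor series of this value at $v_0$ is $F_\Lambda$.

The element $\rho$ moves each vector by an element of $\C_p\lambda+Y$. So it preserves $v_0+W+Y$, and therefore $\cB$. It induces an isomorphism $A_\Lambda\to A_{\rho\Lambda}$ modulo $p^2$, which respects the principal polarizations and acts on the crystal as $\rho$. By uniqueness, this isomorphism lifts to the deformations attached to $\rho^{-1}\cdot v$ and $v$.
\end{proof}

The next lemma is where we use the failure of Proposition \ref{prop_W}.

\begin{lem} \label{lem_indep}
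The basis contains forms $F^{(0)},\dots,F^{(n)}$ with the following property. For every non-zero $P\in\Z[X_0,\dots,X_n]$, the series $P(F^{(0)}_{\Lambda_0},\dots,F^{(n)}_{\Lambda_0})$ on $\cL$ is non-zero and has order at most $(2+\deg P)^C$.
\end{lem}

\begin{proof}
The Betti realization of $V$ has signature $(k+2,2)$. Let $\mathcal D$ be the component of $\{v\in V_\C:Q(v)=0,\ (v,\overline v)<0\}$ containing $v_0$. Let $X$ be its quotient by a neat arithmetic subgroup of $\mathrm{Spin}(V)$ preserving $H_1(E^d,\Z)$. Then $X$ is an algebraic $\C^\times$-bundle over an orthogonal Shimura variety. It carries a polarized variation of Hodge structure with fibre $V$, whose top Hodge piece at $v$ is the line $\C v$.

The functions $F_{\Lambda_0}$ are orthogonal modular forms of non-zero weight, hence regular functions on $X$. The space $\im v$ determines $\C v$, so these functions define a map with finite fibres. Their transcendence degree on $\cL$ is therefore the dimension of the Zariski closure $Z$ of $\cL$ in $X$. We claim that $\dim Z>n$.

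Suppose not. Then $\cL$ is an analytic branch of $Z$. Restrict the variation to the smooth locus of $Z$, with a base point on this branch. Every open piece of $\cL$ has affine span $v_0+U$, where $U=(W+Y)\otimes\C$. By analytic continuation, monodromy preserves $v_0+U$, hence $U$.

By \cite[Proposition 1.13]{Deligne}, $V_\C$ is a direct sum of complex subvariations which are irreducible as local systems. The top Hodge piece is a line, so it lies in one summand. This summand contains all points of $\cL$, hence $v_0$ and $U$. By irreducibility it equals $U$. Monodromy is defined over $\Q$, so every conjugate of $U$ under $\mathrm{Aut}(\C)$ is also an irreducible subrepresentation. It meets $U$ because $\dim U>\frac12\dim V$, and so it equals $U$. Thus $U$, and with it $W\otimes\C=U\cap T_\C$, is Betti-rational and contains $v_0$. This contradicts our assumption and proves the claim.

So we can choose $n+1$ forms which are algebraically independent on $\cL$. To bound the order, restrict to the line $(y,z)=t\,\mathbf x$, where $\mathbf x\in\C^n$ has algebraically independent coordinates. This does not change the order of a series with algebraic coefficients.

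Along this line $v$ is an algebraic function of $t$, regular at $t=0$. Consider $t$, $v$, the moduli point of $A_{\Lambda_0,v}$ in an affine \'etale chart, and the matrix of parallel transport. The Kodaira--Spencer isomorphism and the Gauss--Manin connection express their $t$-derivatives as regular functions of these same quantities near $t=0$. So our $n+1$ functions are polynomials on a fixed non-singular trajectory of a polynomial vector field. On such a trajectory, a polynomial of degree $D$ either vanishes identically or has order $O(D^C)$ \cite{Gab}.
\end{proof}

\subsection{Two $p$-adic lemmas}

The first is a Schwarz lemma of the kind introduced by Serre \cite{Serre}.

\begin{lem} \label{lem_schwarz}
Let $\Psi(y)$ be analytic and bounded by $1$ for $|y|_p\leq r_0$. Suppose that it vanishes to order at least $\mu$ on an $m$-grid contained in $|y|_p\leq r_0/p$. Then $|\Psi(y)|_p\leq p^{-\mu p^m}$ for $|y|_p\leq r_0/p$.
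\end{lem}

\begin{proof}
Assume $\Psi\neq0$. For a ball $\mathfrak b$ of $\Q_p^k$ in the domain, rescale $\mathfrak b$ to $\Z_p^k$ and $\Psi$ to Gauss norm $1$. Let $\deg\mathfrak b$ be the degree of the reduction, a polynomial over $\overline\F_p$. If $\mathfrak b$ meets the grid, then $\deg\mathfrak b\geq\mu$.

Let $\mathfrak b'$ be one of the $p^k$ maximal proper sub-balls of $\mathfrak b$, and expand $\Psi$ about a point of $\mathfrak b'$. A term of degree less than $\deg\mathfrak b'$ cannot be dominant on $\mathfrak b$. So the reduction on $\mathfrak b$ has multiplicity at least $\deg\mathfrak b'$ at the corresponding point of $\F_p^k$.

The multiplicities of a non-zero polynomial at the points of $\F_p^k$ add up to at most $p^{k-1}$ times its degree \cite{DKSS}. Hence $\deg\mathfrak b\geq p\min\deg\mathfrak b'$. Also $\deg\mathfrak b\geq\max\deg\mathfrak b'$. It follows that on $|y|_p\leq r_0/p$ some dominant term has degree at least $\mu p^m$. This gives the bound.
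\end{proof}

The second is a variant of Gel'fond's criterion (see \cite[Chapter 5]{Wald}), with the usual proof by resultants. No bound on the degrees is needed, because the polynomials are small on a whole disc. We write $\mathrm M$ for the Mahler measure.

\begin{lem} \label{lem_gelfond}
Let $\vartheta\in\C_p$ with $|\vartheta|_p\leq1$, and let $c>0$. For non-zero $P\in\Z[X]$ put
\[
h_j(P)=\deg P+\frac{\log\mathrm M(P)}{j},\qquad
o_j(P)=-\frac1{j^2}\log\sup_{|x-\vartheta|_p\leq e^{-j^2}}|P(x)|_p .
\]
If for every large integer $j$ some $P$ satisfies $o_j(P)\geq c\,h_j(P)>0$, then $\vartheta$ is algebraic.
\end{lem}

\begin{proof}
Both functions are additive on products, so the inequality holds for some irreducible $P_j\in\Z[X]$. For $j>1/c$ it is not a constant, hence it is primitive. Put $\varrho=e^{-(j+1)^2}$.

For each root $x$ of $P_j$ or $P_{j+1}$ with $|x|_p\leq1$, write $\max(\varrho,|x-\vartheta|_p)=\varrho^{a(x)}$, so that $0\leq a(x)\leq1$. The sum of the $a(x)$ over the roots of either polynomial $P$ is $o_{j+1}(P)$. For a root $x$ of $P_j$ and a root $x'$ of $P_{j+1}$ we have
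\[
|x-x'|_p\leq\varrho^{\min(a(x),a(x'))}\leq\varrho^{a(x)a(x')}.
\]
Also $(j+1)^2o_{j+1}(P_j)\geq j^2o_j(P_j)$. With $h=h_j(P_j)h_{j+1}(P_{j+1})$, the resultant of the two polynomials therefore satisfies
\[
|\mathrm{Res}|_p\leq e^{-c^2j^2h},\qquad |\mathrm{Res}|\leq e^{(2j+2)h}.
\]
For large $j$ it must vanish, so $P_{j+1}=\pm P_j$. The resulting fixed polynomial has $|P(\vartheta)|_p\leq e^{-cj^2}$ for all large $j$.
\end{proof}

\subsection{Proof of Proposition \ref{prop_W}}

Let $j$ be a large integer. Choose a prime $\ell$ and an integer $m$ with
\[
2^j\leq\ell\leq2^{j+1},\qquad j^3\leq p^m<pj^3 .
\]

\emph{The auxiliary function.} For $P\in\Z[X_0,\dots,X_n]$ of degree less than $D$ in each variable, put
\[
\Psi_\Lambda=P(F^{(0)}_\Lambda,\dots,F^{(n)}_\Lambda)\in\Qb[[y,z]].
\]
We require $\Psi_\Lambda$ to vanish to order $D$ for all reduced $\Lambda$. This is a system of at most $\ell^CD^n$ linear equations over $K_\ell$ in $D^{n+1}$ unknowns. Take for $D$ a sufficiently large fixed power of $\ell$. By Lemma \ref{lem_height} and Siegel's lemma \cite[Lemme 1.3.1]{Wald}, there is a solution $P\neq0$ with integer coefficients bounded by $e^{CjD}$.

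\emph{Choice of a lattice.} For $0\leq i\leq\ell^{1/10}$, let $\Sigma_i$ be the set of $(\ell^{1/2}+i\ell^{2/5})$-good lattices. Let $\mu_i$ be the least weighted order of $\Psi_\Lambda$ for $\Lambda\in\Sigma_i$. The sequence $\mu_i$ is non-increasing. Lemma \ref{lem_reduced} and \eqref{eq_equiv} give $\mu_i\geq D$. Since $\Lambda_0\in\Sigma_0$, Lemma \ref{lem_indep} gives $\mu_0\leq\ell^C$. So there is an index $i$ with
\[
\mu_{i+1}\geq0.99\,\mu,\qquad\text{where }\mu:=\mu_i .
\]

For $\Lambda\in\Sigma_i$, let $I_\Lambda(y,z)$ be the part of $\Psi_\Lambda$ of weight $\mu$. Choose a reduced $\Lambda_1\in\Sigma_i$ with $I_{\Lambda_1}\neq0$. Introduce variables $S=(S_1,\dots,S_r)$, and consider the polynomials
\[
I_\Lambda\big(y,-\tfrac12Q(y)S\big).
\]
Fix a monomial in $y$ whose coefficient is non-zero for $\Lambda=\Lambda_1$. Let $\Theta_\Lambda(S)$ be its coefficient for general $\Lambda\in\Sigma_i$. Then $\deg\Theta_\Lambda\leq\mu/2$.

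\emph{The $p$-adic estimate.} We claim that for every $\Lambda\in\Sigma_i$, the coefficient of $(S-s)^{\mathbf n}$ in $\Theta_\Lambda$ has $p$-adic absolute value at most
\begin{equation} \label{eq_small}
C^\mu\ \text{ for all }\mathbf n,\qquad C^\mu p^{-0.09\mu p^m}\ \text{ if }|\mathbf n|\leq0.45\mu .
\end{equation}
On $\cB$ write $\Psi_\Lambda=\sum_{\mathbf n}\Psi_{\mathbf n}(y)z'^{\mathbf n}$. By Lemma \ref{lem_padic}, $|\Psi_{\mathbf n}|_p\leq r_0^{-|\mathbf n|}$.

Let $a$ run over the vectors which Lemma \ref{lem_neighbours} provides for $\Lambda$. The points
\[
v_a=\rho_a^{-1}\cdot v_0=v_0+\frac{\varpi}{\kappa\ell}(a-a_0)
\]
have $z'=0$. Since $\varpi\in\Z_p\setminus\{0\}$, their $y$-coordinates form an $m$-grid in $|y|_p\leq r_0/p$.

We have $\rho_a\Lambda\in\Sigma_{i+1}$. So the germ of $\Psi_{\rho_a\Lambda}$ at $v_0$ lies in the ideal
\[
\sum_{e\geq0}\mathfrak m^{\max(0,\,\mu_{i+1}-2e)}\,(z')^e,
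\]
where $\mathfrak m$ is the maximal ideal. The automorphism $\rho_a$ of $\cB$ preserves the functions $z'$. By Lemma \ref{lem_padic}, the germ of $\Psi_\Lambda$ at $v_a$ lies in the corresponding ideal at $v_a$.

Thus for $|\mathbf n|\leq0.45\mu$ the function $\Psi_{\mathbf n}$ vanishes to order at least $0.09\mu$ on the grid. Lemma \ref{lem_schwarz} and Cauchy's inequality give the bounds \eqref{eq_small} for the Taylor coefficients of $\Psi_{\mathbf n}$ of degree $\mu-2|\mathbf n|$. Let $\Psi^*_{\mathbf n}$ be the homogeneous part of that degree. Since $\Psi_\Lambda$ has no terms of weight less than $\mu$, equation \eqref{eq_z0} gives
\[
I_\Lambda\big(y,-\tfrac12Q(y)S\big)=\sum_{|\mathbf n|\leq\mu/2}\Psi^*_{\mathbf n}(y)\big(-\tfrac12Q(y)\big)^{|\mathbf n|}(S-s)^{\mathbf n}.
\]
This proves the claim.

\emph{The norm.} We have $D\leq\mu\leq\ell^C$. By Lemma \ref{lem_height}, there is a positive integer $\Delta'$ such that the coefficients of $\Delta'\Theta_{\Lambda_1}$ are integers of $K_\ell$ with all conjugates bounded by $e^{Cj\mu}$. Put $\mu^*=\mu\,[K_\ell:K]$ and
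\[
\Theta=\prod_{\sigma\in\Gal(K_\ell/K)}\sigma(\Delta'\Theta_{\Lambda_1})=\prod_\sigma\Delta'\Theta_{\sigma\Lambda_1}.
\]
This is a non-zero polynomial of degree at most $\mu^*/2$. Its coefficients are integers of $K$ with conjugates bounded by $e^{Cj\mu^*}$. Every $\sigma\Lambda_1$ lies in $\Sigma_i$, so \eqref{eq_small} applies to every factor. Hence, for any fixed $C_1\geq1$ and all large $j$,
\begin{equation} \label{eq_final}
|\Theta(S)|_p\leq e^{-0.44j^2\mu^*}\qquad\text{whenever }|S-s|_p\leq C_1e^{-j^2}.
\end{equation}

\emph{The contradiction.} If $r=0$, then $\Theta$ is a non-zero integer of $K$, and \eqref{eq_final} contradicts the product formula.

If $r=1$, put $\Theta'=\Theta$. If $r=2$, let $\chi(S)=0$ be the conic through $s$, and let $\chi^e$ be the exact power of $\chi$ dividing $\Theta$. Then $e\leq\mu^*/4$. Choose a partial derivative $\partial$ with $\partial\chi\neq0$, and put $\Theta'=\partial^e\Theta/e!$. This polynomial has integral coefficients and does not vanish identically on the conic. In both cases, Cauchy's inequality bounds $|\Theta'|_p$ by $e^{-0.19j^2\mu^*}$ on the ball in \eqref{eq_final}.

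Parametrize the line, or the conic, by rational functions $S=\pi(X)$ over $K$, in such a way that $s=\pi(\vartheta)$ with $|\vartheta|_p\leq1$. For a suitable $C_1$, the map $\pi$ sends the disc $|X-\vartheta|_p\leq e^{-j^2}$ into that ball. Clear the denominators in $\Theta'(\pi(X))$ and take the norm from $K$ to $\Q$. We obtain a non-zero $P_j\in\Z[X]$ which satisfies, in the notation of Lemma \ref{lem_gelfond},
\[
h_j(P_j)\leq C\mu^*,\qquad o_j(P_j)\geq0.19\,\mu^* .
\]
This holds for every large $j$. By Lemma \ref{lem_gelfond}, $\vartheta$ is algebraic, and hence so is $s$. This contradicts the minimality of $W$. Proposition \ref{prop_W}, and with it Theorem \ref{thm_E}, is proved. \qed

\end{document}
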